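\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}

\title[Hard sphere Boltzmann flows with bounded density]
{On continuation and relaxation of inhomogeneous hard sphere Boltzmann flows with bounded density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an unbounded mass density is the only possible obstruction to global existence and to relaxation for the space inhomogeneous hard sphere Boltzmann equation on the three dimensional torus. The initial datum is any continuous non-negative function lying below a Maxwellian. It may be large and may contain vacuum. As long as the density is bounded above, the solution stays below a Maxwellian and can be continued. At a finite breakdown time the density must blow up at least at a power rate. If the density is bounded on the whole lifespan, then the solution is global, lies below one fixed Maxwellian, and converges exponentially to equilibrium. Nothing is assumed on the local energy or the local entropy, and no lower bound on the density is needed. The proof rests on a pointwise Povzner lemma by angular averaging, which controls collisions between fast and slow particles. Collisions between two fast particles are controlled by a sublinear bound on the gain operator and by an estimate of the flux through moving discs.
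\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study a gas of identical hard spheres in a periodic box. Its distribution function $f(t,x,v)\ge0$ depends on time $t\ge0$, position $x\in\T^3$ and velocity $v\in\R^3$, and solves the Boltzmann equation. Data lying below a Maxwellian give a unique solution of the same kind for a short time \cite{KS,Lanford}. This is also the class in which the equation has been derived from Newton's laws, by Lanford \cite{Lanford} for short times and by Deng, Hani and Ma \cite{DHM1,DHM2} for as long as a Maxwellian upper bound persists. For large data it is not known whether the bound persists forever, and the global theory provides only renormalized solutions \cite{DL}.

Since the equation contains compressible fluid dynamics as a limit, singularities of fluid type are hard to exclude; see \cite{JSWZZ} on blow-up for very hard potentials. This leads to the \emph{conditional regularity problem}: can a solution break down, or fail to relax, while its macroscopic fields remain under control?

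For kernels without angular cutoff, with hard or moderately soft potentials, the problem was solved in a series of works including \cite{Sil,IMS} and completed by Imbert and Silvestre \cite{IS}. They assume that the mass density is bounded above and below, and that the energy and entropy densities are bounded above. Henderson, Snelson and Tarfulea \cite{HST} showed that, in part of this range, upper bounds on the mass and energy densities suffice for continuation. These results use the diffusive character of the non-cutoff operator, which hard spheres do not have.

For hard spheres, the large data theorem of Desvillettes and Villani \cite{DV} on relaxation, and its exponential version by Gualdani, Mischler and Mouhot \cite{GMM}, assume that high Sobolev norms and moments of $f$ are bounded uniformly in time. A recent constructive approach avoiding Sobolev regularity is \cite{Lee}. Duan, Huang, Wang and Yang \cite{DHWY} obtained global solutions of large amplitude, under smallness of the relative entropy and of an integral norm. To our knowledge, no criterion for continuation or for relaxation in terms of the density alone was available.

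In this work we solve the conditional regularity problem for hard spheres under the single hypothesis
\[
\rho(t,x):=\int_{\R^3}f(t,x,v)\dd v\le K .
\]
We show that it implies a Maxwellian upper bound, uniform in time, and exponential convergence to equilibrium. In particular, neither the energy density nor $\|f\|_{L^\infty}$ can blow up unless $\rho$ does. We do not prove that $\rho$ stays bounded, so global existence for large data remains open.

Our main tool comes from the space homogeneous theory. Povzner's inequality \cite{Pov}, sharpened through angular averaging by Bobylev \cite{Bob}, shows that the loss term dominates the gain term in moments of high order. Gamba and Pavi\'c-\v Coli\'c \cite{GP} carried this out for gas mixtures by the following scheme. An exact identity for the colliding energies is averaged over the scattering parameter, which gives a constant that decays with the order of the weight. The order is then fixed so that the loss prevails. Finally, exponential bounds with a small rate follow from polynomial ones by a continuity argument, as in \cite{ACGM}.

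Our argument resembles that scheme and uses its last step. Velocity moments at a fixed point $x$ do not satisfy closed inequalities, so we work pointwise along characteristics. For homogeneous solutions, pointwise polynomial bounds and the use of integrals over planes go back to Carleman \cite{Car} and Arkeryd \cite{Ark83}. Pointwise Maxwellian bounds are due to Gamba, Panferov and Villani \cite{GPV}. Their comparison argument takes as input a Gaussian moment bound, which in our setting would have to be known uniformly in $x$.

The pointwise Povzner lemma handles collisions of a fast particle with a much slower one. The new difficulty lies in collisions between two fast particles. Such particles are rare in total, by conservation of energy, but they could gather in a small region. We use the density bound in two ways. First, Busemann's inequality on plane sections yields
\[
\|Q^+(f,f)\|_{L^\infty_v}\le C\rho^{4/3}\|f\|_{L^\infty_v}^{2/3},
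\]
which is sublinear in $\|f\|_{L^\infty_v}$ and has no weights. Second, the density bound limits the total collision rate, and hence the number of fast particles crossing any moving disc. Followed backwards through one collision, a characteristic spreads over exactly such a disc, so it rarely meets a second fast particle. Iterating Duhamel's formula to turn velocity averages into space averages is an idea of Vidav \cite{Vid}, used in \cite{Guo,DHWY}. Here it is used with two dimensional averages and without any smallness of the data.

Section~\ref{sec:main} fixes the notation and states the results. Section~\ref{sec:model} collects properties of the model, and Section~\ref{sec:pov} proves the Povzner lemma. Section~\ref{sec:poly}, on polynomial bounds, is the core of the paper. The theorems are proved in Sections~\ref{sec:gauss}, \ref{sec:unif} and \ref{sec:conv}. The Appendix states the four results that we quote.

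\section{Notation, Preliminaries and Main Results}\label{sec:main}

\subsection{Notation and Preliminaries}

Let $\T^3=\R^3/\mathbb Z^3$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. The Cauchy problem reads
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=Q^+(f,f)-\nu f,\qquad f(0,x,v)=f_0(x,v),
\end{equation}
where $\nu=\nu[f]$ and
\begin{align*}
Q^+(g,h)(v)&=\frac1{4\pi}\int_{\R^3}\int_{S^2}|v-v_*|\,g(v')h(v'_*)\dd\sigma\dd v_*,\\
\nu[g](v)&=\int_{\R^3}|v-w|\,g(w)\dd w,
\end{align*}
with $v'=\frac12(v+v_*+|v-v_*|\sigma)$ and $v'_*=\frac12(v+v_*-|v-v_*|\sigma)$.

For $w\ne v$, let $E_{v,w}=v+(v-w)^\perp$ be the plane through $v$ orthogonal to $v-w$. A \emph{disc} is a flat two dimensional disc in $\R^3$. Integrals over planes and discs are taken with respect to area, and $[u]_D$ is the mean value of $u$ over a disc $D$.

\subsubsection{Class of solutions}
Throughout, $f_0\not\equiv0$ is continuous and
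\begin{equation}\label{data}
0\le f_0(x,v)\le C_0e^{-\alpha_0|v|^2}
\end{equation}
for some $C_0,\alpha_0>0$. We set $\cE=\iint f_0\langle v\rangle^2\dd v\dd x$.

\begin{definition}[Solution with Maxwellian upper bound]\label{def:sol}
A \emph{solution} on $[0,T]$ is a continuous function $f\ge0$ that satisfies \eqref{BE} along every characteristic $t\mapsto(x+tv,v)$, and such that $f\le C_Te^{-\alpha_T|v|^2}$ on $[0,T]\times\T^3\times\R^3$ for some $C_T,\alpha_T>0$.
\end{definition}

By Theorem~\ref{thm:local} there are a maximal time $T_*\in(0,\infty]$ and a unique $f$ which is a solution on $[0,T]$ for all $T<T_*$. From now on $f$ denotes this solution.

\subsection{Main Results}

\subsubsection{Pointwise Povzner lemma by angular averaging}
When the outgoing velocity $v$ and one incoming velocity $w$ are fixed, the other incoming velocity runs over $E_{v,w}$ as the scattering direction varies. The angular average therefore becomes an integral over this plane.

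\begin{lemma}[Pointwise Povzner lemma]\label{lem:pov}
\textup{(a)} Let $q>2$, $0<\delta<1$, $v\neq0$ and $|w|\le\delta|v|$. Then
\begin{equation}\label{pov a}
\frac{2|v|^q}{\pi|v-w|^2}\int_{E_{v,w}}|y|^{-q}\dd y\le\mathcal C_{q,\delta}:=\frac4{q-2}\,\frac{(1-\delta^2)^{1-q/2}}{(1-\delta)^2}.
\end{equation}
In particular, $\mathcal C_{q,\delta}\le\frac12$ for $q=14$ and $\delta=\frac1{10}$.

\textup{(b)} Let $q=14$ and $\varphi(v)=\alpha\min\{|v|^2,k\}$, with $\alpha,k\ge0$. If $0\le g\le B|v|^{-q}e^{-\varphi}$, then for $v\ne0$
\begin{equation}\label{pov b}
|v|^qe^{\varphi(v)}Q^+(g,g)(v)\le B\Big(\frac12\,\nu[g](v)+\frac C{|v|}\int_{\R^3}g(w)e^{\varphi(w)}|w|^2\dd w\Big),
\end{equation}
where $C$ is an absolute constant.
\end{lemma}

Except in the proof of part (a), we always take $q=14$.

\subsubsection{Propagation of Maxwellian bounds and continuation}

\begin{theorem}[Continuation under a density bound]\label{thm:cont}
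There is an absolute constant $\kappa>0$ with the following properties.
\begin{itemize}
\item[(a)] \textup{(Propagation)} If $T<T_*$ and $\rho\le K$ on $[0,T]\times\T^3$, then
\[
f(t,x,v)\le\Gamma e^{-|v|^2/\Gamma}\quad\text{for }t\le T,\qquad\Gamma=C(2+K+T)^\kappa,
\]
where $C$ depends only on $C_0$ and $\alpha_0$.
\item[(b)] \textup{(Blow-up of the density)} If $T_*<\infty$, there is $c>0$ such that, for all $t<T_*$ close to $T_*$,
\[
\sup_{s\le t}\|\rho(s)\|_{L^\infty(\T^3)}\ge c\,(T_*-t)^{-1/(3\kappa)}.
\]
\end{itemize}
\end{theorem}

\subsubsection{Uniform bounds and relaxation}
Let $M=M(v)$ be the Maxwellian with the same total mass, momentum and energy as $f_0$.

\begin{theorem}[Relaxation under a density bound]\label{thm:relax}
Assume that $\rho$ is bounded on $[0,T_*)\times\T^3$. Then $T_*=\infty$, and there are $C,\alpha,\lambda>0$ such that for all $(t,x,v)$:
\begin{itemize}
\item[(a)] \textup{(Uniform Maxwellian bound)} $f(t,x,v)\le Ce^{-\alpha|v|^2}$;
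\item[(b)] \textup{(Exponential convergence)} $|f(t,x,v)-M(v)|\le Ce^{-\lambda t}e^{-\alpha|v|^2}$.
\end{itemize}
\end{theorem}

\begin{remark}
The constants in Theorem~\ref{thm:cont} are computable, although we make no attempt to optimize $\kappa$. Those in Theorem~\ref{thm:relax} depend on the solution through a compactness argument. The hypothesis of Theorem~\ref{thm:relax} is also necessary for either of its conclusions.
\end{remark}

\begin{remark}
The only assumption that the derivation in \cite{DHM2} makes on the solution at positive times is a Maxwellian upper bound. By Theorem~\ref{thm:cont}, on a fixed time interval it can be replaced by a bound on the density.
\end{remark}

\section{Kinetic Model}\label{sec:model}

In Sections~\ref{sec:model}--\ref{sec:gauss}, the letter $C$ denotes absolute constants.

\subsection{Geometry of collisions}
Write the incoming velocities as $y=v+a$ and $w=v+b$. The collision laws say that $a\perp b$ and $v_*=v+a+b$. Carleman's representation \cite{Car} is
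\begin{equation}\label{carleman}
\begin{split}
Q^+(g,h)(v)&=\frac1\pi\iint g(v+a)h(v+b)\,\delta_0(a\cdot b)\dd a\dd b\\
&=\frac1\pi\int_{\R^3}\frac{h(w)}{|v-w|}\int_{E_{v,w}}g(y)\dd y\dd w .
\end{split}
\end{equation}
We use it to define $Q^+(g,h)$ at every $v$, for all non-negative Borel functions $g,h$. The form is symmetric and monotone. By symmetry, $Q^+(g,g)$ is twice the integral over $|a|\le|b|$, that is,
\begin{equation}\label{disc form}
Q^+(g,g)(v)=2\int_{\R^3}g(w)\,|v-w|\,[g]_{D_{v,w}}\dd w\le2\,(\sup g)\,\nu[g](v),
\end{equation}
where $D_{v,w}\subset E_{v,w}$ is the disc of center $v$ and radius $|v-w|$.

Given $v\neq 0$, we split a function $g\ge0$ into its slow part $g_v=g\one_{\{|w|\le|v|/10\}}$ and its fast part $g^v=g-g_v$. Then
\begin{equation}\label{split}
Q^+(g,g)(v)\le2Q^+(g,g_v)(v)+Q^+(g^v,g^v)(v).
\end{equation}

\subsection{Bounds on the gain operator}
Other estimates of $Q^+$ without loss of weight can be found in \cite{Jiang}. The one we need follows from Busemann's inequality.

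\begin{lemma}[Sublinear bound]\label{lem:sub}
For bounded integrable $g,h\ge0$ and every $v$,
\begin{equation}\label{sub}
Q^+(g,h)(v)\le C(\sup g)^{1/3}\|g\|_{L^1}^{2/3}\,(\sup h)^{1/3}\|h\|_{L^1}^{2/3}.
\end{equation}
\end{lemma}

\begin{proof}
In polar coordinates $w=v+r\xi$, formula \eqref{carleman} reads
\[
Q^+(g,h)(v)=\frac1\pi\int_{S^2}\Big(\int_0^\infty h(v+r\xi)\,r\dd r\Big)\Big(\int_{v+\xi^\perp}g\Big)\dd\xi .
\]
Splitting the radial integral at a point and optimizing gives
\[
\int_0^\infty h(v+r\xi)\,r\dd r\le C(\sup h)^{1/3}\Big(\int_0^\infty h(v+r\xi)\,r^2\dd r\Big)^{2/3}.
\]
So the first factor has $L^{3/2}(S^2)$ norm at most $C(\sup h)^{1/3}\|h\|_{L^1}^{2/3}$. By Theorem~\ref{thm:bus}, the second has $L^3(S^2)$ norm at most $C(\sup g)^{1/3}\|g\|_{L^1}^{2/3}$. H\"older's inequality concludes.
\end{proof}

\begin{lemma}[Localization in velocity]\label{lem:loc}
Let $0\le g\le n$, $\|g\|_{L^1}\le K$, $0<\eps<1$ and $r_1=\eps^{-2}(K/n)^{1/3}$. Then
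\[
Q^+(g,g)(v)\le C\eps\,n\,\nu[g](v)+Cn^{2/3}\Big(\int_{|w-v|\le r_1}g(w)\dd w\Big)^{4/3}.
\]
\end{lemma}

\begin{proof}
Write $g=g_1+g_2+g_3$, according to whether $|w-v|$ lies in $[0,\eps r_1]$, $(\eps r_1,r_1]$ or $(r_1,\infty)$. Then
\[
Q^+(g,g)\le Q^+(g_1+g_2,g_1+g_2)+Q^+(g_2+g_3,g_2+g_3)+2Q^+(g_1,g_3).
\]
By \eqref{sub}, the first term gives the last term of the statement. The mass of $g_2+g_3$ is at most $K$, and also at most $\nu[g](v)/(\eps r_1)$. By \eqref{sub} again, the second term is at most
\[
Cn^{2/3}K^{1/3}\frac{\nu[g](v)}{\eps r_1}=C\eps\,n\,\nu[g](v).
\]
Finally, \eqref{carleman} gives $Q^+(g_1,g_3)(v)\le n\eps^2r_1^2\int g_3(w)|v-w|^{-1}\dd w\le\eps^2n\,\nu[g](v)$.
\end{proof}

\subsection{Conservation laws and flux through moving discs}
Solutions conserve total mass, momentum and energy, and satisfy the entropy inequality. In particular $\iint f\langle v\rangle^2\dd v\dd x=\cE$. Since $|v|$, $|v'|$ and $|v-v_*|$ are all at most $|v|+|v_*|$, the bound $\rho\le K$ implies
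\begin{equation}\label{rate}
\iint\big(Q^+(f,f)+\nu f\big)|v|\dd v\dd x\le2\iiint f(v)f(v_*)(|v|+|v_*|)^2\dd v\dd v_*\dd x\le8K\cE .
\end{equation}
For $v\in\R^3$ and $e\in S^2$, define the flux
\[
J_{v,e}(t,x)=\int_{|w|\ge|v|/20}f(t,x,w)\,|w|\,|(w-v)\cdot e|\dd w .
\]
We estimate it by a multiplier argument in the spirit of \cite{LP}.

\begin{lemma}[Flux through a moving disc]\label{lem:flux}
Assume $\rho\le K$ on $[t_1,t_2]\times\T^3$, with $K\ge1$. For all $x_0$, $v$ and $e$,
\[
\int_{t_1}^{t_2}\int_{z\perp e,\ |z|\le1}J_{v,e}(t,x_0+tv+z)\dd z\dd t\le C\cE\Big(\frac1{\langle v\rangle}+K(t_2-t_1)\Big).
\]
\end{lemma}

\begin{proof}
By a covering, it suffices to treat $|z|\le\frac14$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $\{|z|\le\frac14\}$ and supported in $\{|z|<\frac12\}$, a ball that embeds in $\T^3$. Let $H$ be smooth and non-decreasing, with $H=0$ on $(-\infty,-1]$ and $H=1$ on $[1,\infty)$. Put $\omega(w)=|w|\one_{\{|w|\ge|v|/20\}}$ and, with $z=x-x_0-tv$ and $\beta>0$,
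\[
\phi(t,x,w)=\omega(w)\operatorname{sign}\big((w-v)\cdot e\big)\,H(z\cdot e/\beta)\,\chi(z).
\]
Since $\omega(w)|w-v|\le21|w|^2$,
\[
(\partial_t+w\cdot\nabla_x)\phi\ge\omega(w)\,|(w-v)\cdot e|\,\beta^{-1}H'(z\cdot e/\beta)\,\chi(z)-C|w|^2 .
\]
We test \eqref{BE} with $\phi$. As $|\phi|\le\omega\le C\langle w\rangle^2/\langle v\rangle$, the terms at times $t_1$ and $t_2$ are at most $C\cE/\langle v\rangle$. As $|\phi|\le|w|$, the collision term is at most $8K\cE(t_2-t_1)$, by \eqref{rate}. Hence
\[
\int_{t_1}^{t_2}\int_{\T^3}J_{v,e}\,\beta^{-1}H'(z\cdot e/\beta)\,\chi(z)\dd x\dd t\le C\cE\Big(\frac1{\langle v\rangle}+K(t_2-t_1)\Big).
\]
The function $J_{v,e}$ is continuous, so we may let $\beta\to0$.
\end{proof}

\subsection{Duhamel formula}
For $0\le s\le t$, set
\begin{align*}
U_s(t,x,v)&=\exp\Big(-\int_0^s\nu(t-s',x-s'v,v)\dd s'\Big),\\
\cI[u](t,x,v)&=\int_0^tU_s(t,x,v)\,u(t-s,x-sv,v)\dd s .
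\end{align*}
Then
\begin{equation}\label{duhamel}
f=U_t\,f_0(x-tv,v)+\cI[Q^+(f,f)],\qquad\cI[\nu]=1-U_t\le1 .
\end{equation}
To treat finite and infinite time intervals together, we use the following hypothesis, in which $T<T_*$ and $L\ge2$:
\begin{equation}\label{HL}
\rho(t,x)\le L,\quad U_s(t,x,v)\le e^{1-s/L}\qquad\text{for all }0\le s\le t\le T\text{ and all }x,v.\tag{$\mathrm H_L$}
\end{equation}
The second condition is automatic if $L\ge T$. It implies $\cI[1]\le eL$.

Under \eqref{HL}, we write $X\lesssim Y$ if $X\le C'L^{\kappa'}Y$, where $\kappa'$ is absolute and $C'$ depends only on $C_0$, $\alpha_0$, $\cE$ and the parameter $\eps$ of Section~\ref{sec:poly}. That parameter will be fixed as an absolute constant. Neither $C'$ nor $\kappa'$ depends on $T$, and $\cE$ is bounded in terms of $C_0$ and $\alpha_0$.

\section{Proof of Povzner Lemma~\ref{lem:pov}}\label{sec:pov}

\begin{lemma}[Energy identity on the scattering plane]\label{lem:energy}
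Let $w_\perp$ be the orthogonal projection of $w$ onto $(v-w)^\perp$. For $y=v+a\in E_{v,w}$,
\begin{equation}\label{energy}
|y|^2=|v|^2-|w_\perp|^2+|a+w_\perp|^2 .
\end{equation}
In particular $|v|^2\le|y|^2+|w|^2$, and $\{y\in E_{v,w}:|y|<|v|\}$ is a disc of radius $|w_\perp|\le|w|$.
\end{lemma}

\begin{proof}
Since $a\perp v-w$, we have $a\cdot v=a\cdot w=a\cdot w_\perp$. Expand $|v+a|^2$ and complete the square.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pov}]
(a) By \eqref{energy}, in polar coordinates centered at $a=-w_\perp$,
\[
\int_{E_{v,w}}|y|^{-q}\dd y=\frac{2\pi}{q-2}\big(|v|^2-|w_\perp|^2\big)^{1-q/2}.
\]
Now use $|w_\perp|\le\delta|v|$ and $|v-w|\ge(1-\delta)|v|$. For $q=14$ and $\delta=\frac1{10}$, the constant equals $\frac13(0.99)^{-6}(0.9)^{-2}<0.44$.

(b) We use \eqref{split}. The function $r\mapsto\min\{r,k\}$ is non-decreasing and subadditive, so Lemma~\ref{lem:energy} gives
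\begin{equation}\label{subadd}
\varphi(v)\le\varphi(y)+\varphi(w)\qquad\text{for }y\in E_{v,w}.
\end{equation}

\subsubsection*{Slow partner} Let $|w|\le|v|/10$. Where $|y|\ge|v|$, we have $\varphi(v)\le\varphi(y)$. The rest of the plane has area at most $\pi|w|^2$, and there $|y|^2\ge0.99|v|^2$. By (a) and \eqref{subadd},
\[
|v|^qe^{\varphi(v)}\int_{E_{v,w}}g\le B\Big(\frac\pi4|v-w|^2+C|w|^2e^{\varphi(w)}\Big).
\]
Multiply by $\frac2\pi g_v(w)/|v-w|$ and integrate in $w$. Since $|v-w|\ge0.9|v|$, this bounds the contribution of $2Q^+(g,g_v)$ by the right-hand side of \eqref{pov b}.

\subsubsection*{Two fast particles} By \eqref{subadd} and \eqref{disc form},
\[
e^{\varphi(v)}Q^+(g^v,g^v)(v)\le Q^+(e^\varphi g^v,e^\varphi g^v)(v)\le CB|v|^{-q}\,\nu[e^\varphi g^v](v).
\]
For $|w|>|v|/10$ we have $|v-w|\le110|w|^2/|v|$, which completes the proof.
\end{proof}

\section{Propagation of polynomial upper bounds}\label{sec:poly}

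\begin{proposition}\label{prop:poly}
Assume \eqref{HL}, and let $N=\sup f$ and $A=\sup|v|^qf$, both over $[0,T]\times\T^3\times\R^3$. Then $N\lesssim1$ and $A\lesssim1$.
\end{proposition}

Both numbers are positive and finite, by Definition~\ref{def:sol}. From \eqref{duhamel} and \eqref{sub} we get $N\le C_0+CL^{7/3}N^{2/3}$, and therefore
\begin{equation}\label{N}
N\lesssim1 .
\end{equation}
To bound $A$ we isolate the contribution of collisions between fast particles. For $v\ne0$, let
\[
G(t,x,v)=|v|^q\,\cI\big[Q^+(f^v,f^v)\big](t,x,v),\qquad\text{so that}\quad0\le G\le|v|^qf .
\]
Fix $0<\eps<1$ and define
\begin{equation}\label{nr}
n(v)=A\Big(\frac{20}{|v|}\Big)^q,\qquad r(v)=\min\Big\{\frac{|v|}2,\Big(\frac\eps{L\,n(v)}\Big)^{1/4}\Big\}.
\end{equation}
Thus $f(t,x,w)\le n(v)$ for $|w|\ge|v|/20$. A disc is called \emph{admissible} if its center $v$ is not $0$ and its radius lies in $[r(v),|v|/2]$. Its orientation is arbitrary.

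\begin{lemma}[Fast collisions are negligible on average]\label{lem:key}
There is $\Xi\lesssim1$ such that, for all $t\le T$, $x\in\T^3$ and all admissible discs $D$,
\[
[G(t,x,\cdot)]_D\le C\eps A+\Xi .
\]
The constant $C$ is absolute; in particular it does not depend on $\eps$ or $L$.
\end{lemma}

\begin{proof}
Let $D$ have center $v$, radius $r$ and unit normal $e$. Put $R=|v|$, $n=n(v)$ and $g=f\one_{\{|w|\ge R/20\}}$. For $y\in D$ we have $R/2\le|y|\le3R/2$. Hence $f^y\le g$ and
\begin{equation}\label{Gg}
G(t,x,y)\le\frac{CA}n\,\cI[Q^+(g,g)](t,x,y),\qquad g(w)\le n\Big(\frac R{20|w|}\Big)^q\one_{\{|w|\ge R/20\}}.
\end{equation}

\subsubsection*{Step 1. (Three simple cases)}
If $LnR^4\le16\eps$, then \eqref{disc form} and \eqref{Gg} give $Q^+(g,g)(y)\le Cn^2R^4$, so $G\le C\eps A$ on $D$. Next, we always have
\begin{equation}\label{trivial}
G\le(2R)^qN\quad\text{on }D.
\end{equation}
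This is at most $C\eps A$ if $n\ge N/\eps$, and it is $\lesssim1$ if $R\le1$.

We may therefore assume $LnR^4>16\eps$, $n<N/\eps$ and $R>1$. Then $r(v)$ equals the second term in \eqref{nr}. With $m=n^{-1/3}$, and using \eqref{N}, we obtain
\begin{equation}\label{range}
1\lesssim m\lesssim R^{4/3},\qquad r\gtrsim m^{3/4}.
\end{equation}

\subsubsection*{Step 2. (Tangential and transversal partners)}
Let $r_1=\eps^{-2}L^{1/3}m$ and $\eta=mR^{-7/8}$. At each space-time point, and for $y\in D$, split the mass of $g$ in the ball $\{|w-y|\le r_1\}$ as $\rho_1+\rho_2$. Here $\rho_1$ comes from the slab $\{|(w-v)\cdot e|\le\eta\}$, and $\rho_2$ from its complement. Lemma~\ref{lem:loc} gives
\[
Q^+(g,g)(y)\le Cn\big(\eps\,\nu(y)+m\rho_1^{4/3}+m\rho_2^{4/3}\big).
\]
By \eqref{Gg} and $\cI[\nu]\le1$,
\begin{equation}\label{Gsplit}
G\le CA\Big(\eps+\cI[m\rho_1^{4/3}]+\cI[m\rho_2^{4/3}]\Big)\quad\text{on }D .
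\end{equation}

\subsubsection*{Step 3. (Term $\rho_1$)}
By \eqref{Gg}, the integral of $g$ over any plane section of the ball is at most $Cn\min\{r_1,R\}^2\le Cn\,r_1^{5/4}R^{3/4}$. Thus
\[
\rho_1\lesssim m^{-3}\,\eta\,m^{5/4}R^{3/4}=m^{-3/4}R^{-1/8},
\]
and consequently
\begin{equation}\label{rho1}
\cI[m\rho_1^{4/3}]\lesssim R^{-1/6}.
\end{equation}

\subsubsection*{Step 4. (Term $\rho_2$)}
Let $J=J_{v,e}$. We have $\rho_2\le L$ and $\rho_2\le20J/(R\eta)$. Since $m/(R\eta)=R^{-1/8}$,
\[
m\rho_2^{4/3}\le\min\big\{mL^{4/3},\ 20L^{1/3}R^{-1/8}J\big\}.
\]
We use the first bound for $s\le\tau:=\eps/(mL^{4/3})$ and the second for $s>\tau$. Setting $J=0$ at negative times, we get
\begin{equation}\label{rho2}
\big[\cI[m\rho_2^{4/3}](t,x,\cdot)\big]_D\le\eps+CL^{1/3}R^{-1/8}\,\Sigma,
\end{equation}
where
\[
\Sigma=\int_\tau^\infty\frac{e^{-s/L}}{\pi s^2r^2}\int_{z\perp e,\ |z|\le sr}J(t-s,x-sv+z)\dd z\dd s .
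\]
Split this integral into the intervals $[S,2S]$, with $S=2^i\tau$ and $i\ge0$. The disc $\{z\perp e,\ |z|\le2Sr\}$ is covered by $C(1+S^2r^2)$ unit discs. Applying Lemma~\ref{lem:flux} to each of them,
\begin{align*}
\Sigma&\lesssim\sum_Se^{-S/L}\Big(1+\frac1{S^2r^2}\Big)\Big(\frac1R+S\Big)\\
&\lesssim\frac{\log(2+L/\tau)}R+L+\frac1{R\tau^2r^2}+\frac1{\tau r^2}.
\end{align*}
By \eqref{range},
\[
\frac1\tau\lesssim m\lesssim R^{4/3},\qquad\frac1{\tau^2r^2}\lesssim m^{1/2}\lesssim R^{2/3},\qquad\frac1{\tau r^2}\lesssim m^{-1/2}\lesssim1 .
\]
As $R>1$, it follows that $\Sigma\lesssim1$.

\subsubsection*{Conclusion}
From \eqref{Gsplit}, \eqref{rho1} and \eqref{rho2},
\[
[G(t,x,\cdot)]_D\le C\eps A+\Xi_1AR^{-1/8}\qquad\text{with }\Xi_1\lesssim1 .
\]
If $\Xi_1R^{-1/8}\le\eps$, the proof is complete. Otherwise $R\lesssim1$, and \eqref{trivial} gives $G\lesssim1$ on $D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poly}]
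Let $\Theta=C\eps A+\Xi$ be the bound of Lemma~\ref{lem:key}, with $\Xi\lesssim1$ enlarged so that $|v|^qf_0\le\Theta$.

\subsubsection*{Step 1. (From discs to planes)}
For every plane $E$ and every $a>0$, we claim that
\begin{equation}\label{planes}
\int_{E\cap\{|y|\ge a\}}G(t,x,y)\,|y|^{-q}\dd y\le C\,\Theta\,a^{2-q}.
\end{equation}
Let $y\in E$ with $|y|\ge a$. The points $z\in E$ with $|z-y|\le|y|/3$ fill an area $\pi|y|^2/9$. They satisfy $\frac23|y|\le|z|\le\frac43|y|$ and $|z-y|\le|z|/2$. Therefore
\[
|y|^{-q}\le C\int_{E\cap\{|z|\ge a/2\}}|z|^{-q-2}\,\one_{\{|y-z|\le|z|/2\}}\dd z .
\]
Discs of center $z$ and radius $|z|/2$ are admissible. By Fubini's theorem, the left-hand side of \eqref{planes} is at most $C\Theta\int_{E\cap\{|z|\ge a/2\}}|z|^{-q}\dd z\le C\Theta a^{2-q}$.

\subsubsection*{Step 2. (Slow partners)}
Define
\[
P=\sup\Big\{\frac{2|v|^q}{\pi|v-w|^2}\int_{E_{v,w}}f(t,x,y)\dd y:\ t\le T,\ x\in\T^3,\ v\ne0,\ |w|\le\frac{|v|}{10}\Big\}.
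\]
By \eqref{pov a}, $P\le A/2<\infty$. By \eqref{carleman}, $2|v|^qQ^+(f,f_v)(v)\le P\nu$. So \eqref{split} and \eqref{duhamel} give
\begin{equation}\label{FPG}
|v|^qf\le\Theta+P+G .
\end{equation}
We insert this bound into the definition of $P$. The planes involved lie in $\{|y|\ge|v|/2\}$, by Lemma~\ref{lem:energy}. The Povzner estimate \eqref{pov a} and \eqref{planes} then yield $P\le\frac12(\Theta+P)+C\Theta$. Hence $P\le C\Theta$, and \eqref{FPG} becomes
\begin{equation}\label{FG}
|v|^qf\le C\Theta+G .
\end{equation}

\subsubsection*{Step 3. (From averages to pointwise bounds)}
We claim that
\[
[f^v]_{D_{v,w}}\le C\Theta|v|^{-q}\qquad\text{whenever }|v-w|\ge r(v).
\]
If $|v-w|\le|v|/2$, the disc is admissible, and the claim follows from \eqref{FG} and Lemma~\ref{lem:key}. If $|v-w|>|v|/2$, the disc has area at least $\pi|v|^2/4$, and the claim follows from \eqref{FG} and \eqref{planes} with $a=|v|/10$.

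We use the claim in \eqref{disc form}. For $|v-w|<r(v)$ we simply bound $f^v$ by $n(v)$. Recalling \eqref{nr},
\[
|v|^qQ^+(f^v,f^v)(v)\le C\Theta\,\nu+C|v|^qn(v)^2r(v)^4\le C\Theta\,\nu+\frac{C\eps A}L .
\]
Applying $\cI$ gives $G\le C\Theta$ at every point. By \eqref{FG},
\[
A\le C\eps A+C\,\Xi,
\]
with $C$ absolute. We fix $\eps$ so that $C\eps\le\frac12$, and obtain $A\lesssim1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:cont} (Propagation of Maxwellian bounds)}\label{sec:gauss}

\begin{proposition}\label{prop:gauss}
Assume \eqref{HL}. There is $\Gamma\lesssim1$ such that $f\le\Gamma e^{-|v|^2/\Gamma}$ for $t\le T$.
\end{proposition}

\begin{proof}
Let $0<\alpha\le\alpha_0/2$, to be chosen. For $k\ge0$, put $\varphi_k(v)=\alpha\min\{|v|^2,k\}$ and
\[
B_k=\sup_{[0,T]\times\T^3\times\R^3}|v|^qe^{\varphi_k(v)}f .
\]
We have $B_0=A$ and $B_k\le B_{k'}\le e^{\alpha(k'-k)}B_k$ for $k\le k'$. So $B_k$ is finite and continuous in $k$. Set
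\[
A_0=\sup|v|^qe^{\alpha_0|v|^2/2}f_0,\qquad\bar B=\max\{4A_0,eA\},\qquad\bar E=1+\sup_{t\le T,\,x}\int f|v|^2\dd v .
\]
By Proposition~\ref{prop:poly}, these three numbers are $\lesssim1$. They do not depend on $\alpha$.

\subsubsection*{Bound on $B_k$}
Suppose that $B_k\le2\bar B$ and $2\bar B\alpha^{9/2}\le1$. Splitting at $|w|=\alpha^{-1/2}$,
\[
\int fe^{\varphi_k}|w|^2\dd w\le e\bar E+CB_k\alpha^{9/2}\le C\bar E .
\]
Then \eqref{pov b} and \eqref{duhamel} give
\[
|v|^qe^{\varphi_k}f\le A_0+B_k\Big(\frac12+\frac{C_1L\bar E}{|v|}\Big),
\]
with $C_1\ge1$ absolute. Let $R_1=4C_1L\bar E$. For $|v|\ge R_1$, the right-hand side is at most $A_0+\frac34B_k$. For $|v|\le R_1$, the left-hand side is at most $eA$, provided $\alpha R_1^2\le1$. Hence $B_k\le\bar B$.

\subsubsection*{Conclusion}
Take $\alpha=\min\{\alpha_0/2,\,R_1^{-2},\,(2\bar B)^{-2/9}\}$, so that $1/\alpha\lesssim1$ and $\alpha\le1$. We have shown that $B_k\le2\bar B$ implies $B_k\le\bar B$. Since $B_0\le\bar B$, continuity gives $B_k\le\bar B$ for all $k$. Letting $k\to\infty$, we find $f\le\bar Be^{-\alpha|v|^2}$ for $|v|\ge1$. For $|v|\le1$ we use \eqref{N}.
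\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Part (a) is Proposition~\ref{prop:gauss} with $L=2+K+T$. For (b), let $K(t)=\sup_{s\le t}\|\rho(s)\|_{L^\infty}$. By (a), and by Theorem~\ref{thm:local} applied to the datum $f(t)$,
\[
T_*-t\ge c\,\Gamma^{-3}\ge c'\,(2+K(t)+T_*)^{-3\kappa}.
\]
This gives the stated bound for $t$ close to $T_*$.
\end{proof}

\begin{remark}[The whole space]
Theorem~\ref{thm:cont} also holds for $x\in\R^3$ if $\cE<\infty$, with constants depending on $\cE$ as well. The torus was used only to know that $\iint f\langle v\rangle^2\le\cE$. In $\R^3$, let $Y_\ell=\iint f\langle v\rangle^2e^{-\langle x/\ell\rangle}$. Splitting the flux at $|v|=\sqrt\ell$ and using Definition~\ref{def:sol} gives $Y_\ell'\le\ell^{-1/2}Y_\ell+C_T'\ell^2e^{-\alpha_T\ell/2}$ on $[0,T]$. The required bound follows as $\ell\to\infty$.
\end{remark}

\section{Proof of Theorem~\ref{thm:relax} (a) (Uniform Maxwellian bound)}\label{sec:unif}

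Assume $\rho\le K$ on $[0,T_*)\times\T^3$, with $K\ge2$. Then $T_*=\infty$ by Theorem~\ref{thm:cont}. We must prove \eqref{HL} with $L$ independent of $T$, which requires a lower bound on $\nu$ along every characteristic.

Lower bounds obtained from Duhamel's formula, as in \cite{Mou,Bri}, use an upper bound on the collision frequency. Here this means a bound on
\[
j(t,x)=\int f(t,x,w)|w|\dd w,
\]
which is not yet known uniformly in time. The next lemma shows that only an arbitrarily small power of $\sup j$ is lost.

\begin{lemma}[Filling of the vacuum]\label{lem:vac}
For every $\theta>0$ there are $T_0\ge1$ and $c_\theta>0$ with the following property. If $t_0\ge T_0$, $\Lambda\ge2$ and $j\le\Lambda$ on $[0,t_0+1]\times\T^3$, then
\[
\int_{t_0}^{t_0+1}\nu(t,x+tv,v)\dd t\ge c_\theta\Lambda^{-\theta}\qquad\text{for all }x\in\T^3,\ v\in\R^3.
\]
\end{lemma}

\begin{proof}
Write $\ell(t)=x+tv$, and let $V\ge1$ be a parameter. We bound $f(t,\ell(t),w)$ from below for many pairs $(t,w)$. The symbol $\mathbb E$, and probabilities, refer to the uniform distribution of $(t,w)$ on $[t_0,t_0+1]\times\{|w|\le V\}$.

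\subsubsection*{Step 1. (Absorption)}
In this step constants depend only on $K$ and $\cE$. Let
\[
X(t,w)=\int_0^{1/V}\nu(t-s,\ell(t)-sw,w)\dd s\le K+\int_0^{1/V}j(t-s,\ell(t)-sw)\dd s .
\]
We claim that
\begin{equation}\label{EX}
\mathbb EX\le C_2\big(1+V^{-1}\log\Lambda\big).
\end{equation}
Split the last integral into the intervals $[S/2,S]$, with $S=2^{-i}/V$ and $i\ge0$. Those with $S\le1/\Lambda$ contribute at most $1$ in total. There are at most $3\log\Lambda$ others. Changing $t$ into $t+s$, the expectation of the part over $[S/2,S]$ is at most
\[
X_S:=\int_{t_0-1}^{t_0+1}\int_{S/2}^S\frac3{4\pi V^3}\int_{|w|\le V}j(t,\ell(t)+sv-sw)\dd w\dd s\dd t .
\]

Suppose first that $S|v|\ge1$. Fix $t$, and let $p$ be the probability density on $\T^3$ of $\ell(t)+sv-sw$, for uniformly distributed $(s,w)$. The points $\ell(t)+sv$ form a segment in $\R^3$ of length $S|v|/2\ge\frac12$. For a given $z$, this segment meets at most $CS|v|$ of the balls of radius $SV\le1$ centered on $z+\mathbb Z^3$, each along a length at most $2SV$. Therefore
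\[
p(z)\le C(SV)^{-3}\,SV=C(SV)^{-2},\qquad\|p\|_{L^2}\le\|p\|_{L^\infty}^{1/2}\le\frac C{SV}.
\]
By the Cauchy--Schwarz inequality, $\|j(t)\|_{L^2}^2\le K\cE$. Hence $X_S\le C/V$.

Suppose now that $S|v|<1$. Let $e_1,e_2,e_3$ be an orthonormal basis. For $|w'|\ge2|v|$ we have $|w'|\le2|w'-v|\le2\sum_i|(w'-v)\cdot e_i|$, so
\[
j\le2K|v|+\Big(2K\sum_{i=1}^3J_{v,e_i}\Big)^{1/2}.
\]
For fixed $s$, the point $\ell(t)+sv-sw$ is uniformly distributed in a ball of radius $sV\le1$ that moves with velocity $v$. Slice this ball into discs normal to $e_i$ and apply Lemma~\ref{lem:flux}. The integral of $J_{v,e_i}$ over the moving ball and over $t\in[t_0-1,t_0+1]$ is at most $CsV$, so its mean value is at most $C(sV)^{-2}$. By Jensen's inequality, $X_S\le CS|v|+C/V$.

The terms $S|v|<1$ add up to at most $2$, and \eqref{EX} follows. We now fix $V=\max\{1,4C_2/\theta\}$.

\subsubsection*{Step 2. (Emission)}
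By Theorem~\ref{thm:lions}, every sequence of times tending to infinity has a subsequence along which $f(t)$ converges in $L^1$ to a Maxwellian independent of $x$. All these limits have the mass of $f_0$, and their energy and entropy do not exceed those of $f_0$. So their mean velocities are bounded, and their temperatures are bounded above and below. They therefore all lie above one positive Maxwellian $\underline M$, and $h=(\underline M-f)_+$ satisfies $\|h(t)\|_{L^1_{x,v}}\to0$ as $t\to\infty$.

Since $f\ge\underline M-h\ge0$, estimate \eqref{sub} gives
\[
Q^+(f,f)\ge Q^+(\underline M,\underline M)-2Q^+(\underline M,h)\ge\underline M\,\nu[\underline M]-C_{\underline M}\|h(t,x,\cdot)\|_{L^1_v}^{2/3}.
\]
Let $2c_V>0$ be the minimum of $\underline M\,\nu[\underline M]$ on $\{|w|\le V\}$. By Markov's inequality, the measure of
\[
Z_t=\Big\{z\in\T^3:\ \min_{|w|\le V}Q^+(f,f)(t,z,w)<c_V\Big\}
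\]
tends to $0$ as $t\to\infty$.

Let $Y(t,w)$ be the proportion of those $s\in[\frac1{2V},\frac1V]$ for which $\ell(t)-sw\in Z_{t-s}$. For such $s$ and fixed $t$, the law of $\ell(t)-sw$ on $\T^3$ has a density bounded by an absolute constant. So there is $T_0\ge1$, independent of $x$, $v$ and $\Lambda$, such that $\mathbb EY\le\frac18$ when $t_0\ge T_0$.

\subsubsection*{Conclusion}
By Markov's inequality and \eqref{EX}, with probability at least $\frac12$ we have both $X\le4C_2+\theta\log\Lambda$ and $Y\le\frac12$. For these pairs $(t,w)$, formula \eqref{duhamel} gives
\[
f(t,\ell(t),w)\ge\frac{c_V}{4V}\,e^{-4C_2}\Lambda^{-\theta}.
\]
The event $|v-w|\le V/2$ has probability at most $\frac18$. Multiplying by $|v-w|$ and integrating over the remaining pairs proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relax} (a)]
By Proposition~\ref{prop:poly}, there are $C_3$ and $\kappa_1\ge1$, independent of $T$ and $L$, such that \eqref{HL} implies
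\[
\Lambda(T):=2+\sup_{[0,T]\times\T^3}j\le C_3L^{\kappa_1}.
\]
Apply Lemma~\ref{lem:vac} with $\theta=1/(2\kappa_1)$. Given $T$, the number $\Lambda(T)$ is finite, and we set
\[
L=\max\{K,\ T_0+1,\ \Lambda(T)^\theta/c_\theta\}.
\]
An interval $[t-s,t]\subset[0,T]$ contains at least $s-T_0-1$ disjoint unit intervals lying in $[T_0,T]$. On each of them, the integral of $\nu$ along a characteristic is at least $1/L$. Hence $-\log U_s\ge(s-T_0-1)/L\ge s/L-1$, so \eqref{HL} holds. It follows that
\[
\Lambda(T)\le C_3L^{\kappa_1}\le C_4\Lambda(T)^{1/2},
\]
with $C_4$ independent of $T$. Thus $\Lambda(T)\le C_4^2$, and \eqref{HL} holds for all $T$ with a single value of $L$. Proposition~\ref{prop:gauss} concludes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:relax} (b) (Exponential convergence)}\label{sec:conv}

Constants may now depend on the solution. We keep the value of $L$ found above. Put $h=f-M$ and $d(t,x)=\int|h|\langle v\rangle\dd v$. By part (a), $|h|\le Ce^{-\alpha|v|^2}$ for some $\alpha>0$, and $d$ is bounded.

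\subsubsection*{Step 1. (Convergence in $L^1$)}
By part (a), every limit in Theorem~\ref{thm:lions} has the mass, momentum and energy of $f_0$, and so equals $M$. Hence $\|d(t)\|_{L^1(\T^3)}\to0$.

\subsubsection*{Step 2. (Uniform convergence)}
Since $Q^+(M,M)=M\nu[M]$,
\[
(\partial_t+v\cdot\nabla_x+\nu)h=Q^+(h,f+M)-M\nu[h].
\]
By \eqref{sub}, the right-hand side is at most $Cd^{2/3}$ in absolute value. Using \eqref{HL},
\begin{equation}\label{h}
|h(t,x,v)|\le Ce^{-t/L}+C\int_0^te^{-s/L}\,d(t-s,x-sv)^{2/3}\dd s .
\end{equation}
Let $V\ge1$ and $\tau>0$. For $s\ge\tau$, the image of Lebesgue measure on $\{|v|\le V\}$ under $v\mapsto x-sv\in\T^3$ has density at most $C_{V,\tau}$. We integrate \eqref{h} against $\langle v\rangle$ over $|v|\le V$, and use the Gaussian bound for $|v|>V$. This gives
\[
d(t,x)\le Ce^{-\alpha V^2/2}+CV^4\big(e^{-t/L}+\tau\big)+C_{V,\tau}\int_0^te^{-s/L}\|d(t-s)\|_{L^1}^{2/3}\dd s .
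\]
Let $t\to\infty$, then $\tau\to0$, then $V\to\infty$. We find $\|d(t)\|_{L^\infty}\to0$. By \eqref{h}, $\|h(t)\|_{L^\infty_{x,v}}\to0$.

\subsubsection*{Step 3. (The rate)}
By Step 2 and dominated convergence, $\int\sup_x|h(t,x,v)|\langle v\rangle^3\dd v\to0$. So Theorem~\ref{thm:gmm} applies from some time on, and $\|d(t)\|_{L^\infty}$ decays exponentially. By \eqref{h}, so does $\|h(t)\|_{L^\infty_{x,v}}$. Taking the geometric mean with $|h|\le Ce^{-\alpha|v|^2}$ proves (b), with $\alpha/2$ in place of $\alpha$. \qed

\appendix

\section{Results quoted from the literature}

\begin{theorem}[Local theory, \cite{KS,Lanford}]\label{thm:local}
Let $x$ range over $\T^3$ or $\R^3$, and let $f_0$ be continuous and satisfy \eqref{data}. Then \eqref{BE} has a solution in the sense of Definition~\ref{def:sol} on $[0,c\,\alpha_0^2/C_0]$, where $c>0$ is absolute. Two such solutions with the same datum coincide on their common interval of existence.
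\end{theorem}

\begin{theorem}[Busemann's inequality \cite{Bus}, for functions \cite{DPP}]\label{thm:bus}
There is an absolute constant $C$ such that every bounded integrable Borel function $g\ge0$ on $\R^3$ satisfies
\[
\int_{S^2}\Big(\int_{\xi^\perp}g\Big)^3\dd\xi\le C\,(\sup g)\,\|g\|_{L^1}^2 .
\]
\end{theorem}

\begin{theorem}[Compactness for large times, \cite{Lions}; see also \cite{Ark92}]\label{thm:lions}
Let $f$ be a global renormalized solution of \eqref{BE} on $\T^3$, with finite initial entropy and bounded total mass and energy, that satisfies the entropy inequality. Every sequence $t_n\to\infty$ has a subsequence along which $f(t_n)$ converges strongly in $L^1(\T^3\times\R^3)$ to a Maxwellian independent of $x$.
\end{theorem}

A global solution in the sense of Definition~\ref{def:sol} is of this kind. The theorem does not assert that the limit has the energy of $f_0$, and Section~\ref{sec:unif} does not use that.

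\begin{theorem}[Nonlinear stability, {\cite[Section 5]{GMM}}]\label{thm:gmm}
Let $M$ be a Maxwellian independent of $x$, and let $\|h\|_*=\int\|h(\cdot,v)\|_{L^\infty(\T^3)}\langle v\rangle^3\dd v$. There are $\eps_0,C,\lambda>0$ with the following property. If $f_0\ge0$ has the mass, momentum and energy of $M$ and $\|f_0-M\|_*\le\eps_0$, then \eqref{BE} has a unique global conservative solution that is bounded in $\|\cdot\|_*$, and $\|f(t)-M\|_*\le Ce^{-\lambda t}$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{ACGM} R. Alonso, J. A. Ca\~nizo, I. M. Gamba and C. Mouhot, A new approach to the creation and propagation of exponential moments in the Boltzmann equation, \emph{Comm. Partial Differential Equations} \textbf{38} (2013), 155--169.

\bibitem{Ark83} L. Arkeryd, $L^\infty$ estimates for the space-homogeneous Boltzmann equation, \emph{J. Statist. Phys.} \textbf{31} (1983), 347--361.

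\bibitem{Ark92} L. Arkeryd, On the strong $L^1$ trend to equilibrium for the Boltzmann equation, \emph{Stud. Appl. Math.} \textbf{87} (1992), 283--288.

\bibitem{Bob} A. V. Bobylev, Moment inequalities for the Boltzmann equation and applications to spatially homogeneous problems, \emph{J. Statist. Phys.} \textbf{88} (1997), 1183--1214.

\bibitem{Bri} M. Briant, Instantaneous filling of the vacuum for the full Boltzmann equation in convex domains, \emph{Arch. Ration. Mech. Anal.} \textbf{218} (2015), 985--1041.

\bibitem{Bus} H. Busemann, Volume in terms of concurrent cross-sections, \emph{Pacific J. Math.} \textbf{3} (1953), 1--12.

\bibitem{Car} T. Carleman, \emph{Probl\`emes math\'ematiques dans la th\'eorie cin\'etique des gaz}, Almqvist \& Wiksell, Uppsala, 1957.

\bibitem{DPP} S. Dann, G. Paouris and P. Pivovarov, Bounding marginal densities via affine isoperimetry, \emph{Proc. Lond. Math. Soc.} \textbf{113} (2016), 140--162.

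\bibitem{DHM1} Y. Deng, Z. Hani and X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.

\bibitem{DHM2} Y. Deng, Z. Hani and X. Ma, Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.

\bibitem{DV} L. Desvillettes and C. Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, \emph{Invent. Math.} \textbf{159} (2005), 245--316.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, \emph{Ann. of Math.} \textbf{130} (1989), 321--366.

\bibitem{DHWY} R. Duan, F. Huang, Y. Wang and T. Yang, Global well-posedness of the Boltzmann equation with large amplitude initial data, \emph{Arch. Ration. Mech. Anal.} \textbf{225} (2017), 375--424.

\bibitem{GPV} I. M. Gamba, V. Panferov and C. Villani, Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation, \emph{Arch. Ration. Mech. Anal.} \textbf{194} (2009), 253--282.

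\bibitem{GP} I. M. Gamba and M. Pavi\'c-\v Coli\'c, On existence and uniqueness to homogeneous Boltzmann flows of monatomic gas mixtures, \emph{Arch. Ration. Mech. Anal.} \textbf{235} (2020), 723--781.

\bibitem{GMM} M. P. Gualdani, S. Mischler and C. Mouhot, Factorization of non-symmetric operators and exponential $H$-theorem, \emph{M\'em. Soc. Math. Fr.} \textbf{153} (2017).

\bibitem{Guo} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, \emph{Arch. Ration. Mech. Anal.} \textbf{197} (2010), 713--809.

\bibitem{HST} C. Henderson, S. Snelson and A. Tarfulea, Self-generating lower bounds and continuation for the Boltzmann equation, \emph{Calc. Var. Partial Differential Equations} \textbf{59} (2020), Paper No. 191.

\bibitem{IMS} C. Imbert, C. Mouhot and L. Silvestre, Decay estimates for large velocities in the Boltzmann equation without cutoff, \emph{J. \'Ec. polytech. Math.} \textbf{7} (2020), 143--184.

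\bibitem{IS} C. Imbert and L. Silvestre, Global regularity estimates for the Boltzmann equation without cut-off, \emph{J. Amer. Math. Soc.} \textbf{35} (2022), 625--703.

\bibitem{Jiang} J.-C. Jiang, On the sharp regularizing estimate for the gain term of the Boltzmann collision operator, \emph{Comm. Math. Phys.} \textbf{376} (2020).

\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang and K. Zhou, On blow-up for the cut-off Boltzmann equation with very hard potentials, arXiv:2611.02970.

\bibitem{KS} S. Kaniel and M. Shinbrot, The Boltzmann equation. I. Uniqueness and local existence, \emph{Comm. Math. Phys.} \textbf{58} (1978), 65--84.

\bibitem{Lanford} O. E. Lanford III, Time evolution of large classical systems, in \emph{Dynamical Systems, Theory and Applications}, Lecture Notes in Phys. \textbf{38}, Springer, 1975, 1--111.

\bibitem{Lee} D. Lee, Constructive trend to equilibrium for low-regularity Boltzmann and BGK equations, arXiv:2611.23902.

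\bibitem{Lions} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications. I, \emph{J. Math. Kyoto Univ.} \textbf{34} (1994), 391--427.

\bibitem{LP} P.-L. Lions and B. Perthame, Lemmes de moments, de moyenne et de dispersion, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{314} (1992), 801--806.

\bibitem{Mou} C. Mouhot, Quantitative lower bounds for the full Boltzmann equation. I. Periodic boundary conditions, \emph{Comm. Partial Differential Equations} \textbf{30} (2005), 881--917.

\bibitem{Pov} A. Ja. Povzner, The Boltzmann equation in the kinetic theory of gases, \emph{Amer. Math. Soc. Transl. (2)} \textbf{47} (1965), 193--214.

\bibitem{Sil} L. Silvestre, A new regularization mechanism for the Boltzmann equation without cut-off, \emph{Comm. Math. Phys.} \textbf{348} (2016), 69--100.

\bibitem{Vid} I. Vidav, Spectra of perturbed semigroups with applications to transport theory, \emph{J. Math. Anal. Appl.} \textbf{30} (1970), 264--279.

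\end{thebibliography}
\end{document}
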